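# Eigenvalue multiplicities of random regular graphs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $V=[n]$, with $nd$ even, and let $A$ be its adjacency matrix. "Whp" means with probability tending to 1 as $n\to\infty$.

Tao and Vu [TV1] answered a question of Babai by proving that $G(n,1/2)$ has simple spectrum whp. Luh and Vu [LV] extended this to average degree $n^\delta$, and Lopatto and Luh [LL] to polylogarithmic average degree. These proofs use independent edges. We study the question for regular graphs.

**Previous results.** To my knowledge, simplicity of the spectrum of $G_{n,d}$ was not known in any range of degrees, and neither was a constant bound on the multiplicities.

- For fixed $d\ge3$, the delocalization theorem of Huang and Yau [HY] bounds all multiplicities by $(\log n)^{O(1)}$. For growing degrees, the local laws of [BKY, He] give $n^{o(1)}$ in their ranges.
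- Universality is known at the edge [HMY] and in the bulk, for growing degree [BH] and for fixed degree [HHW, O]. It shows that a prescribed gap is nonzero whp, but does not control all gaps at once.
- The nonsingularity theorems [Hu, M, SWYY] concern the single eigenvalue 0.

**New results.**

**Theorem 1.** There is an absolute constant $C_0$ such that, if $C_0\log^3n\le d\le n-1-C_0\log^3n$, then whp all eigenvalues of $G_{n,d}$ are simple.

**Theorem 2.** For every fixed $d\ge3$ there is a constant $m(d)$ such that whp every eigenvalue of $G_{n,d}$ has multiplicity at most $m(d)$.

We do not prove that $m(d)=1$, and we do not treat unbounded degrees below $C_0\log^3n$.

**Method.** The key idea of [TV1, LV] is that a repeated eigenvalue survives in a minor. It forces an eigenvector of the minor to be orthogonal to an independent random row. This is unlikely because eigenvectors have no arithmetic structure.

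In a regular graph, the minor determines the missing row. For Theorem 1 we replace the minor by the compression to $(e_a-e_c)^\perp$. This two-row resampling was used for singularity in [C, SWYY]. For Theorem 2 we replace the minor by a switched graph. Each case needs a new structure theorem for all eigenvectors (Propositions 9 and 13).

An eigenvector is *nontrivial* if it is orthogonal to $\mathbf 1$. We write $N(a)$ for the neighbourhood of $a$, and $N[a]=N(a)\cup\{a\}$.

## 2. Proof of Theorem 1

Complementation replaces $\lambda$ by $-1-\lambda$ on $\mathbf 1^\perp$, and regular graphs of degree at least $(n-1)/2$ are connected. So we may assume $p:=d/(n-1)\le1/2$. Put
$$r=\lceil5\log_2n\rceil,\qquad s=12000r,\qquad L=\lfloor n/\log n\rfloor .$$
In this section $C$ and the constants in $O(\cdot)$ are absolute, $C_0$ is chosen last, and $n$ is large.

For $u\in\mathbb R^V$, a set $D\subset V$ is *$u$-dissociated* if the sums $\sum_{x\in I}u_x$, $I\subset D$, are distinct. Equivalently, no nonzero $\sigma\in\{0,\pm1\}^D$ satisfies $\sigma\cdot u=0$.

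We use two known results.

**(E)** The number of $d$-regular graphs on $V$ is asymptotic to
$$\sqrt2e^{1/4}\big(p^p(1-p)^{1-p}\big)^{\binom n2}\binom{n-1}d^n .$$
This was proved by Liebenau and Wormald [LW], completing work of McKay and Wormald. Hence $\mathbb P(G(n,p)\text{ is }d\text{-regular})\ge(C\sqrt d)^{-n}$.

**(S)** For $d\gg\log n$ there is a coupling in which whp $G(n,p')\subset G_{n,d}$, where $p'=(1-o(1))p$ [DFRS, GIM]; see also [BIM].

### 2.1 The interlacing step

**Lemma 3.** Whp the following holds for all $a\ne c$, with $v=e_a-e_c$. If an eigenspace $E$ is not contained in $v^\perp$, and $y\in E\cap v^\perp$, then $N(a)\setminus N[c]$ contains no $y$-dissociated $r$-set.

*Proof.* Fix $a,c$. Let $S_a=N(a)\setminus N[c]$, $S_c=N(c)\setminus N[a]$ and $S=S_a\cup S_c$. Condition on $S$ and on all edges except those between $\{a,c\}$ and $S$. Then $S_a$ is a uniform subset of $S$ of size $|S|/2$.

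Changing $S_a$ changes $A$ by a matrix of the form $vw^T+wv^T$. So the conditioning determines the compression of $A$ to $v^\perp$, and hence its eigenspaces $F_\lambda$. Whenever possible, fix $y_\lambda\in F_\lambda$ for which $S$ contains a $y_\lambda$-dissociated $r$-set.

Suppose the conclusion fails for $E=\ker(A-\lambda)$. If $z\in F_\lambda$, then $(A-\lambda)z=tv$ for some $t$. Pairing with a vector of $E\setminus v^\perp$ gives $t=0$. Thus $F_\lambda=E\cap v^\perp$, so $y_\lambda$ exists and is an eigenvector of $A$. Therefore
$$0=\langle y_\lambda,Av\rangle=\sum_{x\in S_a}y_\lambda(x)-\sum_{x\in S_c}y_\lambda(x).$$
By dissociativity, at most $2^{|S|-r}$ sets $S_a$ satisfy this, out of at least $2^{|S|}/n$. A union bound over $\lambda,a,c$ gives failure probability at most $n^42^{-r}\le1/n$. ∎

### 2.2 Eigenvectors are far from constant

**Lemma 4.** Fix $K$. Whp:

(a) the graph is connected;

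(b) if $1\le|T|\le Kn/d$, then $V\setminus T$ contains a vertex with no neighbour in $T$ and a vertex with exactly one;

(c) if $|W|\ge0.4n$ and $|X|\ge100$, then some $c\in W$ has $|X\setminus N[c]|\ge|X|/20$.

*Proof.* Use (S). Whp $G(n,p')$ is connected, has all degrees $(1+o(1))d$, and has all codegrees at most $(1/4+o(1))n$. This gives (a), and shows that the additional edges of $G_{n,d}$ have maximum degree $o(d)$.

Let $|T|=t\le Kn/d$. In $G(n,p')$, the number of vertices of each kind in (b) is binomial with mean at least $c_Ktd$, where $c_K>0$. By Chernoff's bound and a union bound over at most $n^t$ sets, whp both numbers exceed $c_Ktd/2$ for every $T$. The additional edges affect only $o(td)$ of these vertices.

If (c) fails, every $c\in W$ has at least $0.9|X|$ neighbours in $X$. Codegrees are at most $0.26n$, so
$$0.324\,n|X|^2\le\sum_c|N(c)\cap X|^2\le d|X|+0.26\,n|X|^2,$$
a contradiction. ∎

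For $w\in\mathbb R^\ell$ and $I\subset[\ell]$, let $f_I$ be the probability mass function of $\sum_{i\in I}\epsilon_iw_i$, where the $\epsilon_i$ are independent fair bits. Define
$$\rho(w)=\mathbb E\|f_I\|_\infty,$$
where $I$ contains each index independently with probability $2p(1-p)\ge p$.

A *matching* $M$ will mean a list of disjoint ordered pairs of vertices, not necessarily edges. Put $\rho_M(y)=\rho\big((y_a-y_b)_{(a,b)\in M}\big)$. If all these differences are nonzero, the Erdős–Littlewood–Offord inequality gives
$$\rho_M(y)\le C\,\mathbb E(1+|I|)^{-1/2}\le C(p|M|)^{-1/2}.\tag{1}$$

**Lemma 5.** Fix a matching $M$ with $|M|\le L$, and disjoint sets $B,R\subset V\setminus V(M)$. Let $y,b\in\mathbb R^V$ be functions of the edges meeting $B$. Then
$$\mathbb P\big(\rho_M(y)\le\theta\text{ and }(Ay)_x=b_x\text{ for all }x\in R\big)\le C^n\theta^{|R|}.$$

*Proof.* We bound the probability that $G(n,p)$ is $d$-regular and satisfies the event. Process the $n'=n-2|M|$ vertices outside $V(M)$ in a fixed order, starting with $B$. At each vertex, reveal its remaining edges.

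Suppose $j$ vertices come after $x$ in this order. First reveal how many neighbours $x$ has in each pair of $M$, and let $I$ be the set of pairs where it has exactly one. Next reveal its edges to the $j$ later vertices. Its degree equals $d$ with conditional probability at most $C(p(j+1))^{-1/2}$.

The choices within the pairs of $I$ are still independent fair bits. If $x\in R$, its equation therefore holds with conditional probability at most $\|f_I\|_\infty$, whose mean is $\rho_M(y)$.

Multiplying, and using $n'!\ge n^{n'}e^{-n}$, we obtain the bound
$$C^n(p^{n'}n'!)^{-1/2}\theta^{|R|}\le C^nd^{-n/2+|M|}\theta^{|R|}.$$
Now apply (E) and $d^{|M|}\le e^n$. ∎

**Lemma 6.** Whp no nontrivial eigenvector takes any value more than $0.6n$ times.

*Proof.* Let $K$ be a large constant. Suppose $Au=\lambda u$ and $y=u-\alpha\mathbf 1$ has support $T$, with $1\le|T|<0.4n$. Then $(Ay)_x=(\lambda-d)\alpha$ for every $x\notin T$. Lemma 4(b) excludes $|T|\le Kn/d$.

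For each larger $T$, fix a matching $M$ of $\lceil Kn/d\rceil$ pairs between $T$ and its complement. Consider the homogeneous equations
$$(Ay)_x=t\qquad(x\notin T\cup V(M))$$
in the $|T|+1$ unknowns $(y|_T,t)$. Some set $B$ of at most $|T|+1$ equations spans them all. The remaining set $R$ has size at least $n/6$.

Fix $T$ and $B$. Using only the edges meeting $B$, choose a solution of the $B$-equations with support exactly $T$, if there is one. On the event under consideration, this solution satisfies the $R$-equations too. By (1) and Lemma 5, the total probability is at most $4^nC^n(C/\sqrt K)^{n/6}$. This is $o(1)$ for large $K$. ∎

### 2.3 Eigenvectors have no arithmetic structure

Call $u$ *locally structured* if no neighbourhood $N(a)$ contains a $u$-dissociated $s$-set. For $g\in\mathbb R^s$, put $\Sigma(g)=\{\sigma\cdot g:\sigma\in\{0,\pm1\}^s\}$.

**Lemma 7.** Whp, for every locally structured $u$ there are $g\in\mathbb R^s$ and $T\subset V$, with $|T|\le L$, such that $u_x\in\Sigma(g)$ for all $x\notin T$.

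*Proof.* The *pattern* of $u$ is the set of $\sigma\in\{0,\pm1\}^V$ with at most $s$ nonzero entries and $\sigma\cdot u=0$. A pattern is determined by a maximal linearly independent subset of it. So there are at most $(2n+1)^{sn}$ patterns.

For $|D|<s$, let $\operatorname{cl}(D)$ be the set of $x$ for which $u_x$ is a $\{0,\pm1\}$-combination of $(u_z)_{z\in D}$. This set depends only on the pattern. If the conclusion fails for $u$, each $\operatorname{cl}(D)$ misses more than $n/\log n$ vertices.

On the other hand, a maximal dissociated subset $D_a$ of $N(a)$ satisfies $|D_a|<s$ and $N(a)\subset\operatorname{cl}(D_a)$.

There are $\exp(O(n\log^2n))$ choices of the pattern and the sets $D_a$. Each choice forbids at least $n^2/(3\log n)$ edges. In $G(n,p)$, their absence has probability at most $\exp(-C_0n\log^2n/3)$. For large $C_0$, a union bound and (E) finish the proof. ∎

The next lemma adapts the greedy approach to inverse Littlewood–Offord theory of [TV2].

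**Lemma 8.** Fix an integer $k\ge1$, and suppose $C_0\ge10k^3$. Let $\Delta\subset\mathbb R$ have size at most $5^s$, and let $5^{-s}/k\le\theta\le1/k$. Then
$$\#\{w\in\Delta^L:\rho(w)\ge\theta\}\le\big(C/(k\theta)\big)^L,$$
where $C$ does not depend on $k$.

*Proof.* Fix such a $w$. Let $m=\lceil k^3\log^2n\rceil$, and let $\kappa_j$ be the average of $\|f_J\|_2^2$ over $j$-subsets $J\subset[L]$.

Since $pL\ge4m$, the random set $I$ has size at least $2m$, except with probability at most $e^{-m/2}\le\theta/2$. When it does, choose two disjoint random $m$-subsets $I_1,I_2\subset I$. Then $\|f_I\|_\infty\le\|f_{I_1}\|_2\|f_{I_2}\|_2$. Hence $\kappa_m\ge\theta/2$.

Put $\delta=m^{-1}\log(2/\theta)$. As $\kappa_0=1$, some $j<m$ has $\kappa_{j+1}\ge(1-\delta)\kappa_j$. For $|J|=j$, define
$$D(J)=\frac1{4(L-j)}\sum_{i\notin J}\|f_J-f_J(\cdot-w_i)\|_2^2 .$$
The parallelogram law gives $\mathbb ED(J)=\kappa_j-\kappa_{j+1}\le\delta\kappa_j$. The sequence $\kappa_j$ is nonincreasing, so
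$$\mathbb E\big[\|f_J\|_2^2-D(J)/(2\delta)\big]\ge\kappa_j/2\ge\theta/4.$$
Thus some $f=f_J$ satisfies both $\|f\|_2^2\ge\theta/4$ and $D(J)\le2\delta\|f\|_2^2$. Let
$$\Gamma=\{z\in\mathbb R:\|f-f(\cdot-z)\|_2\le\|f\|_2/k\}.$$
By Markov's inequality, at most $8\delta k^2L=O(L/\log n)$ indices $i\notin J$ have $w_i\notin\Gamma$.

If $z$ lies in the $k$-fold sumset $k\Gamma$, then $\|f-f(\cdot-z)\|_2\le\|f\|_2$, and so $\langle f,f(\cdot-z)\rangle\ge\theta/8$. These inner products sum to 1 over all $z\in\mathbb R$. Hence
$$k(|\Gamma|-1)\le|k\Gamma|\le8/\theta,$$
which gives $|\Gamma|\le9/(k\theta)$.

To specify $w$, choose $J$ and the exceptional indices, in at most $3^L$ ways. Choose their entries, in at most $|\Delta|^{m+O(L/\log n)}\le C^L$ ways. This determines $\Gamma$, which contains all other entries. ∎

**Proposition 9.** Whp no nontrivial eigenvector is locally structured.

*Proof.* Assume the conclusions of Lemmas 6 and 7. Let $u$ be a counterexample with eigenvalue $\lambda$, and take $g,T$ from Lemma 7. Let $k$ be a large constant.

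*Blocks.* As with the regularized least common denominator of [V, LV], we use the least structured of several blocks.

List $V\setminus T$ in increasing order, and split the consecutive pairs by the parity of their position. Cut these two matchings into matchings $M_1,\dots,M_h$ of exactly $L$ pairs, leaving fewer than $2L$ pairs unused. Note that $hL\le n$.

By Lemma 6, there is also a matching $M_0$ of $L$ pairs in $V\setminus T$ on each of which $u$ takes two different values. By (1), $\rho_{M_0}(u)=o(1)$.

*Discretization.* The *type* of $g$ is
$$\{\tau\in\mathbb Z^s:\|\tau\|_\infty\le n,\ \tau\cdot g=0\}.$$
As with patterns, there are at most $(2n+1)^{s^2}$ types. Fix a representative $g^*$ of each type.

The map $\sigma\cdot g\mapsto\sigma\cdot g^*$ is a bijection from $\Sigma(g)$ to $\Sigma(g^*)$. It turns $u|_{V\setminus T}$ into a vector $u^*$. For every matching $M$ in $V\setminus T$ we have $\rho_M(u)=\rho_M(u^*)$, because the type records all coincidences among the relevant sums.

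Let $\theta$ be the largest number of the form $2^j5^{-s}/k$, $j\ge0$, not exceeding $\min_{0\le i\le h}\rho_{M_i}(u^*)$. If there is none, let $\theta=5^{-s}/k$. Then $\theta\le1/k$, and some $M=M_i$ has $\rho_M(u^*)\le2\theta$.

*Counting.* There are at most $C^n$ choices of $T$, $M_0$, the type and $\theta$. Fix them. The vector $u^*$ is determined by its first entry and its consecutive differences. These lie in $\Delta=\Sigma(g^*)-\Sigma(g^*)$, which has size at most $5^s$.

On each of $M_1,\dots,M_h$ there are at most $(C/(k\theta))^L$ choices of differences. This is trivial if $\theta=5^{-s}/k$, and is Lemma 8 otherwise. So the number of possible $u^*$ is at most
$$5^{s(2L+1)}\big(C/(k\theta)\big)^{hL}\le C^n(k\theta)^{-n}.\tag{2}$$

*Probability.* Fix $u^*$ and $M$, and write $u^*_x=\sigma_x\cdot g^*$. Introduce unknowns $g',g''\in\mathbb R^s$ and $(y_x)_{x\in T}$. For $x\notin T$, put $y_x=\sigma_x\cdot g'$ and $b_x=\sigma_x\cdot g''$. Consider the homogeneous system
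$$(Ay)_x=b_x\qquad(x\notin T\cup V(M)).$$
It has a solution with $g'$ of the given type, namely $y=u$, $g'=g$, $g''=\lambda g$. Some set $B$ of at most $L+2s$ equations spans the system. The remaining set $R$ has size at least $n-5L$.

Fix $B$. Using only the edges meeting $B$, choose a solution of the $B$-equations with $g'$ of the given type, if there is one. It has $\rho_M(y)=\rho_M(u^*)\le2\theta$. On our event it also satisfies the $R$-equations. By Lemma 5 and $\theta\ge n^{-O(1)}$, the probability summed over $B$ is at most
$$2^nC^n(2\theta)^{n-5L}\le C^n\theta^n.$$
Combining this with (2), the total probability is at most $(C/k)^n$. Choose $k>2C$, and then choose $C_0$. ∎

### 2.4 Conclusion

**Lemma 10.** If $|X|=30r$ and $X$ contains no $y$-dissociated $r$-set, then $y$ has fewer than $2^{15r}$ distinct subset sums on $X$.

*Proof.* Write a subset sum as $\tau\cdot y$, with $\tau\in\mathbb Z^X$, $\|\tau\|_1\le30r$, and support as small as possible. Suppose the support has at least $r$ elements. Then it carries a nonzero $\{0,\pm1\}$-vector $\sigma$ with $\sigma\cdot y=0$. Choose its sign so that $\sum_x\sigma_x\operatorname{sgn}\tau_x\le0$.

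Adding $\sigma$ repeatedly until a coordinate first vanishes shrinks the support without increasing $\|\tau\|_1$. This contradicts minimality. So the number of sums is at most
$$\binom{30r}r2^r\binom{31r}r\le(1860e^2)^r<2^{15r}.\qquad∎$$

*Proof of Theorem 1.* Assume the conclusions of Lemmas 3, 4 and 6 and Proposition 9. Suppose an eigenspace $E$ has dimension at least 2. By connectivity, $E\perp\mathbf 1$. Take a two-dimensional subspace $E_0\subset E$ and a nonzero $u\in E_0$. By Proposition 9, some $N(a)$ contains a $u$-dissociated set $X$ of size $12000r$.

By Lemmas 6 and 4(c), there is $c_1$ with $u_{c_1}\ne u_a$ and $|X\setminus N[c_1]|\ge600r$. Choose a nonzero $y\in E_0$ with $y_a=y_{c_1}$.

In the same way, there is $c_2$ with $y_{c_2}\ne y_a$ such that $X\setminus(N[c_1]\cup N[c_2])$ contains a set $X'$ of size $30r$. Choose a nonzero $z\in E_0$ with $z_a=z_{c_2}$. Then $y,z$ form a basis of $E_0$.

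By Lemmas 3 and 10, each of $y,z$ has fewer than $2^{15r}$ subset sums on $X'$. So their linear combination $u$ has fewer than $2^{30r}$. This contradicts the fact that $X'$ is $u$-dissociated. ∎

## 3. Proof of Theorem 2

Now $d\ge3$ is fixed, and constants may depend on $d$. We use the star–edge entropy inequality of Backhausz and Szegedy [BS]. Related quantitative entropy arguments appear in [HH, HHW].

### 3.1 Good graphs

Given a graph, let $x_0$ be a uniform vertex, and let $x_1,\dots,x_d$ be its neighbours in uniformly random order. Write $H$ for Shannon entropy. Call the graph *good* if the following hold, for suitable constants $c,C,\varepsilon_0>0$.

**(G1)** Every nontrivial eigenvector $u$ has eigenvalue $|\lambda|\le d-c$ and satisfies $\|u\|_\infty\le(\log n)^Cn^{-1/2}\|u\|_2$.

**(G2)** Every set of $t\le\varepsilon_0n$ vertices spans at most $(1+\frac1{10d})t$ edges.

**(G3)** Every vertex colouring $\chi$ with at most $n^{1/(2d+2)}$ colours satisfies
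$$H(\chi(x_0),\dots,\chi(x_d))\ge\tfrac d2H(\chi(x_0),\chi(x_1))-n^{-1/3}.$$

**Lemma 11.** Whp $G_{n,d}$ is good.

*Proof.* Property (G1) is proved in [HY]. For the others we may use the configuration model, which is simple with probability bounded below. The usual first moment bound for the failure of (G2) is
$$\sum_{t\le\varepsilon_0n}\big(C(t/n)^{1/(10d)}\big)^t=o(1).$$

For (G3), order each star by its half-edge labels. Let $\pi$ be the empirical law of coloured stars, and $\nu$ the induced law of coloured directed edges. There are $e^{O(\sqrt n\log n)}$ possible $\pi$. Each arises from at most $e^{nH(\pi)}$ assignments of coloured stars to vertices. By Stirling's formula, a given assignment is consistent with the random pairing with probability
$$\frac{\prod_{i<j}(dn\nu_{ij})!\,\prod_i(dn\nu_{ii}-1)!!}{(dn-1)!!}\le e^{-dnH(\nu)/2+O(\sqrt n\log n)}.$$
So whp every colouring has $H(\pi)\ge\frac d2H(\nu)-n^{-1/3}$. By concavity, randomizing the order of the neighbours cannot decrease the star entropy. ∎

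Until Section 3.4 the graph is a fixed good graph. Probabilities refer to sampled vertices, and all estimates are uniform over good graphs and eigenvectors.

Let $\Phi:V\to\mathbb R^j$, with $j\in\{1,3\}$, have as coordinates nontrivial eigenvectors with a common eigenvalue $\lambda$. Take them orthonormal for the uniform probability measure on $V$. The variables $X_i=\Phi(x_i)$ have a common law, are bounded by $(\log n)^{O(1)}$, and satisfy
$$X_d=\lambda X_0-X_1-\dots-X_{d-1}.\tag{3}$$

Put $\gamma=1/(10d+10)$. Take a cubical grid of side $\delta\in[n^{-\gamma},1]$, and let $[z]$ denote the cell containing $z$. Then (G3) applies to the colouring $[\Phi]$. Define
$$\mathcal T=dH([X_0])-H([X_0],\dots,[X_{d-1}]),\qquad\mathcal R=H\big([X_d]\,\big|\,[X_0],\dots,[X_{d-1}]\big).$$
Let $\mathcal I$ be the mutual information of $[X_0]$ and $[X_1]$. Conditional subadditivity gives $\mathcal T\ge(d-1)\mathcal I$, while (G3) gives $\mathcal T-\mathcal R\le\frac d2\mathcal I+o(1)$. Since $d\ge3$,
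$$\mathcal T\le4\mathcal R+o(1)=O(1).\tag{4}$$
The last bound holds because, given the other cells, (3) leaves only $O(1)$ possibilities for $[X_d]$.

The quantity $\mathcal T$ is the relative entropy of the joint law of the cells with respect to their product law. This gives the following tool.

**Transfer principle.** Let $\mathcal E$ be a set of $d$-tuples of points, and let $\mathcal E^+$ be the union of the products of cells that meet it. Let $\mathbb Q$ be the law of $d$ independent copies of $X_0$. By data processing,
$$\mathbb P\big((X_0,\dots,X_{d-1})\in\mathcal E\big)\le\frac{C}{\log(1/\mathbb Q(\mathcal E^+))}.\tag{5}$$
The analogous bound holds for $(X_1,X_d)$, which has the law of $(X_1,X_2)$. It also holds for the four endpoints of two independent uniform directed edges, where the relative entropy is $2\mathcal I=O(1)$.

### 3.2 Anti-concentration of every eigenvector

In this subsection $j=1$ and $\Phi=u$.

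**Lemma 12.** There is $c>0$ such that $\mathcal T\ge c$ for every grid of side $\delta\le n^{-\gamma/20}$, when $n$ is large.

*Proof.* Let $\varepsilon=\min\{\varepsilon_0/(d+2),1/(2d)\}$ and $S(t)=\{x:|u_x|\ge t\}$. Write $S=S(t)$ and $S'=S(t/(2d))$. We claim that $0<|S|\le\varepsilon n$ implies $|S'|>\frac54|S|$.

Suppose not. By the eigenvalue equation, each vertex of $N(S)\setminus S'$ has at least two neighbours in $S'$. In the graph induced on $S'\cup N(S)$, the vertices of $S$ have degree $d\ge3$. So its edges outnumber its vertices by at least $|S|/2-|S'\setminus S|\ge|S|/4$. It has at most $(d+2)|S|$ vertices, contradicting (G2).

By (G1), $|S(1/2)|\ge n(\log n)^{-O(1)}$. Let $t$ be the largest number with $|S(t)|\ge\varepsilon n$. Applying the claim $O(\log\log n)$ times gives $t\ge(\log n)^{-O(1)}$, so $\delta/t\to0$. Also $\mathbb P(|X_0|>t)<\varepsilon$.

Suppose $\mathcal T\to0$ along a sequence of examples. By Pinsker's inequality, $[X_0],\dots,[X_{d-1}]$ are asymptotically independent in total variation. By symmetry, so are any two of $[X_0],\dots,[X_d]$.

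Let $J$ be the union of the cells meeting $\{|z|>5dt\}$. If $X_1\in J$, then by (3) some other $|X_i|$ exceeds $2t$, so its whole cell lies in $\{|z|>t\}$. Hence
$$\mathbb P(X_1\in J)\le d\varepsilon\,\mathbb P(X_1\in J)+o(1).$$
Thus $\mathbb P(X_1\in J)=o(1)$, and the variables $X_i/t$ are tight.

Pass to a subsequence along which $\lambda$ converges and $(X_i/t)_i$ converges in law to $(Z_i)_i$. The $Z_i$ share a characteristic function $\varphi$. The variables $Z_0,\dots,Z_{d-1}$ are independent, and so are $Z_1,Z_d$. Applying (3) to $Z_d$ and to $Z_1+Z_d$ gives
$$|\varphi(\xi)|=|\varphi(\lambda\xi)|\,|\varphi(\xi)|^{d-1},\qquad|\varphi(\xi)|^2=|\varphi(\lambda\xi)|\,|\varphi(\xi)|^{d-2}.$$
So $|\varphi|=|\varphi|^3$. By continuity $|\varphi|\equiv1$, and $Z_0$ is constant. The constant is nonzero because $\mathbb P(|Z_0|\ge1)\ge\varepsilon$. Then (3) forces $\lambda=d$ in the limit, contradicting (G1). ∎

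**Proposition 13.** There is $\beta>0$ such that any $n^\beta$ intervals of length $n^{-\gamma/10}$ together contain $X_0$ with probability $o(1)$.

*Proof.* *Step 1: entropy grows across scales.* Use the nested grids $\omega+2^{-i}\mathbb Z$, with $\omega$ uniform in $[0,1]$. Write $[\cdot]_i$ for their cells and $H_i=H([X_0]_i)$. For each $\omega$, the chain rule gives
$$\mathcal R_i\le d(H_{i+\ell}-H_i)+H\big([X_d]_i\,\big|\,[X_0]_{i+\ell},\dots,[X_{d-1}]_{i+\ell}\big).$$
The finer cells determine $X_d$ to within $2d\,2^{-i-\ell}$. So they predict $[X_d]_i$ up to an adjacent cell, with error probability at most $4d\,2^{-\ell}$ on average over $\omega$. By Fano's inequality and concavity, the average of the last term tends to 0 as $\ell\to\infty$, uniformly in $i$ and $n$.

By (4) and Lemma 12, $\mathcal R_i\ge c/5$ whenever $n^{-\gamma/10}\le2^{-i}\le n^{-\gamma/20}$. For a large constant $\ell$ we get $\mathbb E_\omega(H_{i+\ell}-H_i)\ge c/(10d)$ throughout this range. Summing, we find a constant $\beta>0$ and a grid of side between $n^{-\gamma/10}$ and $2n^{-\gamma/10}$ with
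$$H([X_0])\ge3\beta\log n .$$

*Step 2: almost all the mass lies in light cells.* Use this grid. For a cell $F$, put $h(F)=-\log\mathbb P(X_0\in F)$. For a vertex $x$, put $h(x)=h([u_x])\in[0,\log n]$.

Suppose $h(x_1)>h(x_d)+\sqrt{\log n}$. Then for some integer $0\le t\le\log n+1$, the right side of (3) lies in a cell with $h\le t$, while $h([X_1])\ge t+\sqrt{\log n}-1$.

At most $e^t$ cells have $h\le t$. Given the cells of $X_0,X_2,\dots,X_{d-1}$, this leaves $O(e^t)$ possible cells for $X_1$, each of mass $O(e^{-t-\sqrt{\log n}})$. So this event has $\mathbb Q(\mathcal E^+)=O(e^{-\sqrt{\log n}}\log n)$. By (5), its probability is $O(1/\sqrt{\log n})$. By symmetry,
$$\mathbb E|h(x_1)-h(x_d)|=O(\sqrt{\log n}).$$

For $S\subset V$ of density $\mu$, (G1) gives
$$\mathbb P(x_1\in S,\ x_d\notin S)=\frac{\langle\mathbf 1_S,A^2\mathbf 1_{V\setminus S}\rangle}{nd(d-1)}\ge c\mu(1-\mu).$$
Integrating over the superlevel sets of $h$ yields $\mathbb E|h(x_0)-\mathbb Eh(x_0)|=O(\sqrt{\log n})$.

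Since $\mathbb Eh(x_0)\ge3\beta\log n$, the cells of mass greater than $n^{-2\beta}$ have total mass $o(1)$. The given intervals meet $O(n^\beta)$ other cells, of total mass $O(n^{-\beta})$. ∎

### 3.3 Three eigenvectors

Now let $j=3$, $\delta=n^{-\gamma}$ and $\eta=n^{-\gamma/5}$. A *slab* is the closed $\eta$-neighbourhood of an affine plane.

**Lemma 14.** There is a union of cells $\mathcal L$ such that $\mathbb P(X_0\notin\mathcal L)=o(1)$ and $\mathbb P(X_0\in\mathcal L\cap W)\le n^{-\beta/2}$ for every slab $W$.

*Proof.* Start with all cells. While some slab violates the second condition, delete the cells meeting it. At most $n^{\beta/2}$ slabs are used. Label each deleted cell by the unit normal $\theta$ of the slab that removed it. It remains to show $\mathbb P(X_d\notin\mathcal L)=o(1)$.

Partition $\mathbb R$ into intervals of length $\eta$. For a unit vector $\theta$, call an interval *heavy* if it contains $\theta\cdot X_0$ with probability at least $n^{-\beta}$. Let $D_\theta$ be the union of the cells whose image under $z\mapsto\theta\cdot z$ meets a heavy interval.

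Proposition 13, applied to $\theta\cdot\Phi$, gives $\mathbb P(X_0\in D_\theta)=o(1)$ uniformly in $\theta$. Also, for every interval $J$ of length $O(\eta)$,
$$\mathbb P(\theta\cdot X_0\in J,\ X_0\notin D_\theta)=O(n^{-\beta}).\tag{6}$$

Suppose $X_d$ lies in a deleted cell with label $\theta$. There are two cases.

- *$X_1\in D_\theta$.* This event depends only on the cells of $X_1,X_d$, and would have probability $o(1)$ if they were independent. By transfer, it has probability $o(1)$.
- *$X_1\notin D_\theta$.* Then the right side of (3) lies within $O(\delta)$ of one of the chosen slabs with normal $\theta$. By (6) and a union bound over slabs, $\mathbb Q(\mathcal E^+)=O(n^{-\beta/2})$. By transfer, this case also has probability $o(1)$. ∎

Put $\alpha=\beta/8$.

**Lemma 15.** Let $E$ be an eigenspace of a good graph with $\dim E\ge3$. Choose independent uniform directed edges $(a,b)$ and $(a',b')$, and put $v=e_a-e_{a'}$ and $w=e_b-e_{b'}$. With probability $1-o(1)$:

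(i) $v,w$ define linearly independent functionals on $E$;

(ii) some $u\in E\cap v^\perp\cap w^\perp$ takes the value $u_a$ at most $n^{1-\alpha}$ times.

*Proof.* By (G1), $E\perp\mathbf 1$. Build $\Phi$ from three vectors of $E$. Call a plane *rich* if it contains $\Phi(x)$ for more than $n^{1-\alpha}$ vertices $x$.

Planes have at most $n^3$ distinct nonempty preimages under $\Phi$. A random sample of $\lfloor n^{\beta/4}\rfloor$ vertices misses a given rich plane with probability at most $\exp(-n^{\beta/8}/2)$. So some nonempty set $P$ of at most $n^{\beta/4}$ points of $\Phi(V)$ meets every rich plane. For $z\in P$, let
$$F_z=\det\big(\Phi(a)-z,\ \Phi(a')-z,\ \Phi(b')-\Phi(b)\big).$$

Let $\mathcal E$ be the event that all four points lie in $\mathcal L$ and some $F_z$ vanishes. On $\mathcal E^+$, the four points lie in $\mathcal L$ and some $z$ has $|F_z|\le\delta(\log n)^{O(1)}\le\eta^3$. Expressing this volume as a product of three distances, one of the following holds:

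- $\Phi(a)$ is within $\eta$ of $z$;
- $\Phi(a')$ is within $\eta$ of a line determined by $z,a$;
- $\Phi(b')$ is within $\eta$ of a plane determined by $z,a,a',b$.

For four independent vertices, Lemma 14 bounds the probability of $\mathcal E^+$ by $3|P|n^{-\beta/2}=o(1)$. By transfer and Lemma 14, with probability $1-o(1)$ no $F_z$ vanishes.

In that case $\Phi(a')-\Phi(a)$ and $\Phi(b')-\Phi(b)$ are linearly independent, which gives (i). The plane through $\Phi(a)$ with these two directions avoids $P$, so it is not rich. If $\theta$ is its normal, then $u=\theta\cdot\Phi$ gives (ii). ∎

### 3.4 Following an eigenvalue through switchings

Consider the following Markov chain. Choose independent uniform directed edges $(a,b)$ and $(a',b')$. If the four vertices are distinct and $ab',a'b$ are non-edges, replace $ab,a'b'$ by $ab',a'b$. Otherwise do nothing; this has probability $O(1/n)$.

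On valid proposals, the map $(G,a,b,a',b')\mapsto(G',a,b',a',b)$ is an involution. So the uniform measure is stationary, and the reversed process is the same chain, with the same pairs $(a,a')$.

A valid switching gives $A'=A-vw^T-wv^T$. Let $E=\ker(A-\lambda)$, and suppose Lemma 15(i) holds. If $A'y=\lambda y$, then
$$(A-\lambda)y=(w\cdot y)v+(v\cdot y)w.$$
Pairing with $E$ gives $v\cdot y=w\cdot y=0$. Therefore
$$\ker(A'-\lambda)=E\cap v^\perp\cap w^\perp,\tag{7}$$
and the multiplicity of $\lambda$ drops by exactly 2.

Say that two vertices lie in the same *$\lambda$-class* of a graph if every vector in its $\lambda$-eigenspace takes equal values on them. Call a class *small* if it has at most $n^{1-\alpha}$ vertices. If Lemma 15(ii) also holds, then by (7), $a$ and $a'$ lie in a common small $\lambda$-class of the new graph.

Let $k=\lfloor1/\alpha\rfloor+1$, and run the stationary chain $G_0,\dots,G_k$. Whp all these graphs are good. Suppose $G_0$ has an eigenvalue of multiplicity at least $2k+1$, and select one. Applying Lemma 15 and (7) at each step shows that, outside an event of probability $o(1)$, the following holds:

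> $(*)$ There is an eigenvalue $\lambda$ of $G_k$ such that, for every $1\le i\le k$, the vertices $a_i,a_i'$ used at step $i$ lie in a common small $\lambda$-class of $G_i$.

Now run the chain backwards from $G_k$. There are at most $n$ choices of $\lambda$. Given the reversed history up to $G_i$, the vertices $a_i,a_i'$ are independent and uniform. They lie in a common small $\lambda$-class with probability at most $n^{-\alpha}$. Hence
$$\mathbb P(*)\le n^{1-\alpha k}=o(1).$$
This proves Theorem 2 with $m(d)=2k$. ∎

## References

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[BIM] N. Behague, D. Iľkovič, R. Montgomery, *A proof of the Kim–Vu sandwich conjecture*, arXiv:2510.20765.

[BKY] R. Bauerschmidt, A. Knowles, H.-T. Yau, *Local semicircle law for random regular graphs*, Comm. Pure Appl. Math. (2017).

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

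[C] N. Cook, *On the singularity of adjacency matrices for random regular digraphs*, Probab. Theory Related Fields (2017).

[DFRS] A. Dudek, A. Frieze, A. Ruciński, M. Šileikis, *Embedding the Erdős–Rényi hypergraph into the random regular hypergraph and Hamiltonicity*, J. Combin. Theory Ser. B (2017).

[GIM] P. Gao, M. Isaev, B. McKay, *Sandwiching dense random regular graphs between binomial random graphs*, Probab. Theory Related Fields (2022).

[He] Y. He, *Spectral gap and edge universality of dense random regular graphs*, Comm. Math. Phys. (2024).

[HH] Y. He, J. Huang, *The oriented Kesten–McKay law for random regular digraphs*, arXiv:2609.05297.

[HHW] Y. He, J. Huang, X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[HMY] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, preprint (2024).

[Hu] J. Huang, *Invertibility of adjacency matrices for random d-regular graphs*, Duke Math. J. 170 (2021).

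[HY] J. Huang, H.-T. Yau, *Spectrum of random d-regular graphs up to the edge*, Comm. Pure Appl. Math. (2024), arXiv:2102.00963.

[LL] P. Lopatto, K. Luh, *Tail bounds for gaps between eigenvalues of sparse random matrices*, Electron. J. Probab. (2021).

[LV] K. Luh, V. Vu, *Sparse random matrices have simple spectrum*, arXiv preprint (2018).

[LW] A. Liebenau, N. Wormald, *Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph*, J. Eur. Math. Soc. (2024).

[M] A. Mészáros, *The distribution of sandpile groups of random regular graphs*, Trans. Amer. Math. Soc. (2020).

[O] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026).

[SWYY] Z. Song, H. Wang, S. Yin, K. Yu, *The singularity probability of dense random regular graphs*, arXiv:2610.09380.

[TV1] T. Tao, V. Vu, *Random matrices have simple spectrum*, Combinatorica (2017).

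[TV2] T. Tao, V. Vu, *Inverse Littlewood–Offord theorems and the condition number of random discrete matrices*, Ann. of Math. (2009).

[V] R. Vershynin, *Invertibility of symmetric random matrices*, Random Structures Algorithms (2014).
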